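\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\a{\alpha}
\def\c{\gamma}
\def\d{\delta}
\def\l{\lambda}
\def\n{\nu}
\def\o{\omega}
\def\s{\sigma}
\def\z{\zeta}
\def\th{\theta}
\def\re{\mathbb{R}}
\def\pa{\partial}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Dispersive estimates on polyhedral cones]{Dispersive estimates for Schr\"odinger equations on polyhedral cones in all dimensions}
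\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Schr\"odinger propagator on an arbitrary polyhedral cone of dimension $n$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-n/2})$. There is no loss, and no restriction on the dimension or the angles. Dirichlet and Neumann conditions and Aharonov--Bohm phases are allowed. We deduce the Euclidean dispersive estimate for the wave equation on these cones and, for short times, on bounded polyhedra, as well as the decay estimate for any number of anyons. The proof writes the kernel as a finite sum of oscillatory integrals over broken paths, and combines the convexity of the action with semialgebraic geometry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

We consider a product cone $X=C(Y)$ of dimension $n$ whose cross section $Y$ is made of finitely many spherical simplices. Precisely, let $\mathcal{J}$ be a family of $n$-element subsets of a finite set. To each $J\in\mathcal{J}$ we attach a basis $(e_v^J)_{v\in J}$ of $\re^n$ consisting of unit vectors, such that $e_v^J\cdot e_{v'}^J$ depends only on $v$ and $v'$. The \emph{polyhedral cone} $X$ is obtained from the \emph{cells}
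\begin{align*}
\Sigma_J=\Big\{\sum_{v\in J}u_ve_v^J \Bigm| u_v\geq 0\Big\}
\end{align*}
by identifying points that have the same nonzero coordinates $u_v$. It carries the Lebesgue measure of the cells, and $Y=\{|x|=1\}$. On each \emph{facet} $F$, that is, each face of dimension $n-1$, we impose one of two conditions on $f=(f_\Sigma)\in\bigoplus_\Sigma H^1(\Sigma)$:
\begin{itemize}
\item[(D)] $f_\Sigma|_F=0$ for all cells $\Sigma\supset F$;
\item[(K)] $\o_{\Sigma,F}f_\Sigma|_F$ is the same for all cells $\Sigma\supset F$, where the $\o_{\Sigma,F}$ are given constants of modulus one.
\end{itemize}
Let $H$ be the self-adjoint operator associated with the form $\sum_\Sigma\int_\Sigma|\nabla f_\Sigma|^2$ on this domain. If $F$ lies in only one cell, (K) gives the Neumann condition. Thus $H$ may be the Dirichlet or Neumann Laplacian of any polyhedral cone in $\re^n$, convex or not. Our subject is the dispersive estimate
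\begin{align}\label{eq:disp}
\|e^{itH}\|_{L^1(X)\to L^\infty(X)}\leq C|t|^{-\frac n2}\qquad (t\neq0).
\end{align}

This paper has three aims:
\begin{itemize}
\item To extend Ford's theorem \cite{F} on two-dimensional flat cones to piecewise flat cones of every dimension.
\item To obtain dispersive estimates without loss for the wave equation on these cones and on bounded polyhedra.
\item To treat Aharonov--Bohm interactions among any number of particles.
\end{itemize}
Ford proved \eqref{eq:disp} on the cone over a circle of any radius. The direct analogue in higher dimensions is false. Taira \cite{T} showed that on $C(\rho\mathbb{S}^{n-1})$, $n\geq3$, the estimate holds for $\rho\geq1$ and fails when $\rho<1$ and $\rho^{-1}\notin2\mathbb{N}$. For smooth $Y$, Jia and Zhang proved \eqref{eq:disp} when the conjugate radius exceeds $\pi$ \cite{JZ1}, and later bounded the loss in terms of the multiplicity of conjugate points \cite{JZ2}. These results identify focusing as the obstruction, and suggest that the right analogues of Ford's cones are the piecewise flat ones. The difficulty is that $Y$ is then singular along strata of every codimension, so that a wave can be diffracted many times. Neither the explicit eigenfunctions used in \cite{F,T} nor the smooth parametrices used in \cite{JZ1,JZ2} are available.

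We mention some further work. The wave equation on two-dimensional flat cones was treated in \cite{BFM,Z}, and Strichartz estimates on polygons were proved in \cite{BFHM}. Decay for one particle in an Aharonov--Bohm field is due to Fanelli, Felli, Fontelos and Primo \cite{FFFP}; see \cite{GZZ} for two particles and \cite{DGZ} for the planar wave operators. For corners in higher dimensions, the propagation and diffraction of singularities are described in \cite{V,MVW}. Inside smooth strictly convex domains, the dispersive estimate for waves has a loss \cite{ILP}.

\begin{thm}\label{thm:main}
Let $X$ be a polyhedral cone of dimension $n\geq1$. There exists $C>0$ such that
\begin{align*}
|e^{-TH}(x,y)|\leq C|T|^{-\frac n2}
\end{align*}
for $\Re T>0$ and almost all $x,y\in X$. In particular, \eqref{eq:disp} holds.
\end{thm}

In the next statement, we fix $\beta\in C_c^\infty((0,\infty))$.

\begin{cor}\label{cor:main}
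$(i)$ On a polyhedral cone of dimension $n$, we have
\begin{align}\label{eq:wave}
\|\beta(\sqrt H/\l)e^{it\sqrt H}\|_{L^1\to L^\infty}\leq C\l^n(1+\l|t|)^{-\frac{n-1}{2}}\qquad(\l>0,\ t\in\re).
\end{align}

\noindent$(ii)$ Let $\Omega\subset\re^n$ be the interior of a finite union of $n$-simplices, and let $H=-\Delta_\Omega$ with the Dirichlet or Neumann condition. There exists $t_0>0$ such that \eqref{eq:wave} holds for $\l\geq1$ and $|t|\leq t_0$, and
\begin{align*}
\|\beta(\sqrt H/\l)e^{itH}\|_{L^1\to L^\infty}\leq C|t|^{-\frac n2}\qquad(\l\geq1,\ 0<|t|\leq t_0/\l).
\end{align*}

\noindent$(iii)$ Let $N\geq2$ and $a\in\re$. Let $H_a$ be the Friedrichs extension of the $N$-anyon Hamiltonian
\begin{align*}
\sum_{j=1}^N\Big(-i\nabla_{x_j}+a\sum_{k\neq j}\frac{(x_j-x_k)^\perp}{|x_j-x_k|^2}\Big)^2\qquad(x_j\in\re^2),
\end{align*}
defined on the test functions supported away from the diagonals. Then $\|e^{itH_a}\|_{L^1(\re^{2N})\to L^\infty(\re^{2N})}\leq C|t|^{-N}$.
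\end{cor}

\begin{rem}
The proof gives no control of $C$ in terms of $X$. Since the cones of \cite{T} can be approximated by polyhedral ones, a uniform bound should not be expected.
\end{rem}

\subsection{Expression of the integral kernel}

We work with $K(t)=e^{-tH/2}$ and write
\begin{align*}
\hat x=\frac{x}{|x|},\qquad z=\frac{|x||y|}{t},\qquad d=\frac{n-2}{2},\qquad \Theta=t^{-\frac n2}e^{-\frac{|x|^2+|y|^2}{2t}}.
\end{align*}
Suppose $n\geq2$. Let $P=-\Delta_Y+d^2$, with the conditions inherited from $H$. Let $(\phi_k)$ be an orthonormal basis of $L^2(Y)$ with $P\phi_k=\n_k^2\phi_k$ and $\n_k\geq d$. Separation of variables \cite{C} gives
\begin{align}\label{eq:Cheeger}
K(t,x,y)=\Theta\, z^{-d}\sum_kI_{\n_k}(z)\phi_k(\hat x)\overline{\phi_k(\hat y)}.
\end{align}
For $n=1$, $H$ is a direct sum of Dirichlet and Neumann Laplacians on half-lines. On each pair of cells, $K$ is then a linear combination of $\Theta e^{z}$ and $\Theta e^{-z}$.

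We keep $t$ positive. For a kernel $F$ which is holomorphic in time, we put
\begin{align*}
F_\z(t,x,y)=F(t/\z,x,y),\qquad \z\in Z:=\{\Re\z>0,\ \tfrac12<|\z|<2\}.
\end{align*}
We have to prove $|K_\z|\lesssim t^{-n/2}$. Constants are uniform in $\z$ unless stated otherwise, and identities between kernels hold almost everywhere.

A function of $(t,x,y)$ is a \emph{symbol of size} $\fn=\fn(t,x,y)$ if, after the cells are subdivided into finitely many simplicial cones, it and all its iterated derivatives with respect to $t\pa_t$ and to the fields $u_v\pa_{u_v}$ in $x$ and in $y$ are $O(\fn)$.

The proof is an induction on $n$. Away from its vertex, $X$ is locally a product $\re\times X'$. We build $K$ from the kernels of these products by Levi's method. After finitely many steps the remainder comes only from paths through the vertex, and Yor's formula \cite{Y} describes it explicitly. Every term is an integral of $e^{-\z E}$, where $E$ is the action of a broken path. Section \ref{sec:osc} bounds such integrals by the measure of the set of almost critical paths.

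Several ideas come from other settings. Bounding oscillatory integrals with convex phases by volumes goes back to Bruna, Nagel and Wainger \cite{BNW}. Convexity was applied to billiards near corners by Burago, Ferleger and Kononenko \cite{BFK}. Our metric on the space of paths is the Hessian metric of interior point methods \cite{NN}. Lemma \ref{lem:finite}, which removes the logarithmic losses, is related to the finiteness of asymptotic critical values in \cite{KOS}.

\section{The kernel for small $z$}

Fix $\eta\in C_c^\infty([0,2))$ with $\eta=1$ on $[0,1]$.

\begin{prop}\label{prop:small}
Let $n\geq2$ and $\n\geq d$. Then
\begin{align*}
\eta(z)z^{-d}\sum_{\n_k\geq\n}I_{\n_k}(\z z)\phi_k(\hat x)\overline{\phi_k(\hat y)}
\end{align*}
is a symbol of size $z^{\n-d}$. In particular, $\eta(z)K_\z/\Theta_\z$ is a symbol of size $1$.
\end{prop}

\begin{proof}
The power series of the Bessel function gives
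\begin{align*}
|(z\pa_z)^lI_{\n_k}(\z z)|\leq C_l\frac{(1+\n_k)^l\,2^{\n_k}z^{\n}}{\Gamma(\n_k+1)}\qquad(z\leq2,\ \n_k\geq\n).
\end{align*}
By Lemma \ref{lem:eigen}, the derivatives of $\phi_k$ and the number of eigenvalues grow at most polynomially. So the differentiated series converge.
\end{proof}

\section{Oscillatory integrals over broken paths}\label{sec:osc}

\subsection{Properties of the phase function}

A \emph{chain} consists of linear subspaces $L_0,\dots,L_m$ ($m\geq1$) of a Euclidean space, and of a finite, possibly empty, set $\cL_j$ of linear forms on each $L_j$. We put
\begin{align*}
C_j=\{w\in L_j\mid \ell(w)>0\text{ for }\ell\in\cL_j\},\qquad \cP=C_0\times\dots\times C_m\times(0,\infty)^m.
\end{align*}
We regard $\c=(w_0,\dots,w_m,\tau_1,\dots,\tau_m)\in\cP$ as the path $s\mapsto\c(s)$ whose $j$th segment runs from $w_{j-1}$ to $w_j$ in time $\tau_j$, with velocity $v_j=(w_j-w_{j-1})/\tau_j$. We write
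\begin{align*}
y=w_0,\quad x=w_m,\quad t=\sum_j\tau_j,\quad E=\frac12\sum_j\tau_j|v_j|^2,\quad \Phi=\frac{|x|^2+|y|^2}{2t}-E.
\end{align*}
The \emph{fibre} $\cP(t,x,y)$ is obtained by fixing $t,x,y$. It carries the measure $d\c=\prod_{j=1}^{m-1}dw_j\,d\tau_j$, which is a unit point mass if $m=1$. We use the quadratic forms
\begin{align*}
g_0=\sum_j\frac{d\tau_j^2}{\tau_j^2}+\sum_j\sum_{\ell\in\cL_j}\frac{\ell(dw_j)^2}{\ell(w_j)^2},\qquad g=g_0+\sum_j\tau_j|dv_j|^2.
\end{align*}
The form $g$ is positive definite on each fibre. For $\c'=\c+\d\in\cP$, a direct computation gives
\begin{align}\label{eq:Taylor}
E(\c')=E(\c)+dE_\c(\d)+\frac12\sum_j\tau_j'|v_j'-v_j|^2,\qquad \tau_j'(v_j'-v_j)=\tau_j\,dv_j(\d).
\end{align}
In particular, $E$ is convex.

Let $\Lambda(\c)$ be the least $\rho\geq1$ such that $|dE_\c|\leq\rho\sqrt g$ on the vectors tangent to the fibre. We call $\c$ \emph{$\rho$-critical} if the stronger inequality $|dE_\c|\leq\rho\sqrt{g_0}$ holds on these vectors. Two paths in one fibre are \emph{adjacent} if all the ratios $\tau_j'/\tau_j$ and $\ell(w_j')/\ell(w_j)$, $\ell\in\cL_j$, lie in $[\frac12,2]$. Below, $\rho\geq1$ and the constants depend only on the chain.

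\begin{lem}\label{lem:crit}
$(i)$ Let $\c$ be $\rho$-critical and let $\c'$ be adjacent to $\c$. Then $E(\c')\geq E(\c)-C\rho$. If $E(\c')\leq E(\c)+A\rho$, then
\begin{align*}
|\c'(s)-\c(s)|^2\leq C_A\,\rho\, s(t-s)/t\qquad(0\leq s\leq t).
\end{align*}

\noindent$(ii)$ Let $\c$ be $\rho$-critical. Then $|\Phi(\c)|\leq z+C\rho$, and for $0<s<t$,
\begin{align}
|\c(s)|^2&=\frac{(t-s)^2|y|^2+s^2|x|^2}{t^2}+\frac{2s(t-s)}{t}\big(\Phi(\c)+O(\rho)\big),\label{eq:radial}\\
\Phi(\c|_{[0,s]})&=\frac{(t-s)|y|^2}{st}+\Phi(\c)+O(\rho).\label{eq:partial}
\end{align}

\noindent$(iii)$ If $\Lambda(\c)\leq\rho$, there is a $C\rho^2$-critical path $\c^*$ adjacent to $\c$ with $|E(\c)-E(\c^*)|\leq2\rho^2$. Consequently,
\begin{align}\label{eq:Phi}
|\Phi|\leq z+C\Lambda^2\quad\text{on }\cP.
\end{align}
\end{lem}

\begin{proof}
Let $\c$ be $\rho$-critical. By varying one point, or two durations, we find
\begin{align}\label{eq:laws}
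|(v_{j+1}-v_j)\cdot w|\leq C\rho\max_{\ell\in\cL_j}\frac{|\ell(w)|}{\ell(w_j)},\qquad
\big||v_i|^2-|v_j|^2\big|\leq\frac{C\rho}{\min(\tau_i,\tau_j)},
\end{align}
where $0<j<m$ and $w\in L_j$ in the first inequality. The maximum over the empty set is $0$.

\noindent$(i)$ We have $|dE_\c(\c'-\c)|\leq C\rho$. So \eqref{eq:Taylor} gives the lower bound, and under the additional hypothesis it gives $\sum\tau_j'|v_j'-v_j|^2\leq C_A\rho$. By \eqref{eq:laws} with $w=w_j'-w_j$, Lemma \ref{lem:stab} applies with $\xi_j=v_j$. We apply it from each end of the paths.

\noindent$(ii)$ Comparing each segment with the longest one in \eqref{eq:laws}, we obtain
\begin{align}\label{eq:energy}
\sum_j\tau_j\big||v_j|^2-2E/t\big|\leq C\rho.
\end{align}
Moreover, $|(v_{j+1}-v_j)\cdot w_j|\leq C\rho$. Hence the second derivative of $|\c(s)|^2$ equals $4E/t$ plus a measure of mass $O(\rho)$. The Green function of $[0,t]$ is at most $s(t-s)/t$ at the point $s$, so
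\begin{align*}
|\c(s)|^2=\frac{t-s}{t}|y|^2+\frac st|x|^2-\frac{2s(t-s)}{t}\big(E+O(\rho)\big).
\end{align*}
This is \eqref{eq:radial}. By \eqref{eq:energy}, the action of $\c|_{[0,s]}$ is $Es/t+O(\rho)$, and \eqref{eq:partial} follows. The inequality $E\geq|x-y|^2/2t$ gives $\Phi\leq z$. Since \eqref{eq:radial} is nonnegative when $s|x|=(t-s)|y|$, we also have $\Phi\geq-z-C\rho$. (If $x=0$ or $y=0$, let $s$ tend to an endpoint.)

\noindent$(iii)$ We argue as in Ekeland's principle. With $g,g_0$ frozen at $\c$, minimize $E(\c+\d)+16\rho^2g_0(\d)$ over the vectors $\d$ tangent to the fibre with $g_0(\d)\leq\frac14$. Put $q=g(\d)-g_0(\d)$. By \eqref{eq:Taylor},
\begin{align*}
E(\c+\d)-E(\c)\geq-\rho\big(\tfrac12+\sqrt q\big)+\tfrac13q\geq-2\rho^2.
\end{align*}
So the minimum is attained. Comparison with $\d=0$ shows that the minimizer satisfies $g_0(\d)\leq\frac18$ and $E(\c+\d)\leq E(\c)$. It is therefore an interior point, and the Euler--Lagrange equation shows that $\c^*=\c+\d$ is $C\rho^2$-critical. Now \eqref{eq:Phi} follows from $(ii)$.
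\end{proof}

Lemma \ref{lem:crit} controls the critical paths in one dyadic box of $\cP$, but there are infinitely many boxes. The next lemma sums over them without loss.

\begin{lem}\label{lem:finite}
Let $\c$ range over the $\rho$-critical paths of one fibre. Then the values $E(\c)$ are covered by $C$ intervals of length $C\rho$. For each $s\in(0,t)$, the points $\c(s)$ are covered by $C$ balls of radius $C\sqrt{\rho s(t-s)/t}$.
\end{lem}

\begin{proof}
After replacing each $w_j$ by $w_j/\sqrt\rho$, we may assume $\rho=1$. Let $f(\c)$ be either $E(\c)$ or one coordinate of $\c(s)/\sqrt{s(t-s)/t}$. A \emph{box of ratio} $N\geq2$ is a subset of $\cP$ on which each of the $k$ quantities $\tau_j$, $\ell(w_j)$ is confined to an interval of the form $[a,Na]$. Let $V$ be the image under $f$ of the set of $1$-critical paths lying in a given fibre and a given box of ratio $N$. By Lemma \ref{lem:crit} $(i)$, the values of $f$ at two adjacent $1$-critical paths differ by at most $C$. Hence
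\begin{align*}
|V|\leq C(\log N)^k.
\end{align*}

We use three standard facts \cite{BCR}. Sets defined by first-order formulas from semialgebraic sets are semialgebraic. The members of a semialgebraic family have a bounded number of connected components. A positive semialgebraic function on a half-line is asymptotic to $cN^q$ as $N\to\infty$, with $c>0$ and $q$ rational.

The sets $V$ form a semialgebraic family, with parameters $t,x,y,s,N$ and the position of the box. Let $D(N)$ be the supremum of the lengths of intervals contained in some $V$ of ratio $N$. Then $1+D(N)$ is semialgebraic, nondecreasing and $O((\log N)^k)$. By the third fact, it is bounded. By the second fact, $|V|\leq C$ for all boxes.

Letting the box exhaust $\cP$, we see that the image of all the $1$-critical paths of the fibre has measure at most $C$. This image also has a bounded number of components, which proves the lemma.
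\end{proof}

\subsection{Amplitudes and the non-stationary phase method}

Let $\cT=\sum_j\tau_j\pa_{\tau_j}$.

\begin{defn}\label{def:class}
Let $\fm(t,x,y)\geq0$. A family of kernels $(F_\z)_{\z\in Z}$ on $X$ belongs to $\cK(\fm)$ if it is a finite sum of terms
\begin{align}\label{eq:term}
\int_{\cP(t,x,y)}e^{-\z E}a_\z\,d\c
\end{align}
of the following kind. The chain does not depend on $\z$. The spaces $L_0$ and $L_m$ are identified with $\re^n$ by linear isometries, under which $C_0$ and $C_m$ lie in given cells of $X$. The term is zero unless $y\in C_0$ and $x\in C_m$. The amplitude $a_\z$ is smooth on $\cP$, and there is a measurable weight $\o\geq0$ on $\cP$ such that
\begin{align}
\Big|\frac{d^k}{ds^k}(\cT^la_\z)(\c+s\d)\big|_{s=0}\Big|&\leq C_{kl}\,\o(\c)\,g_\c(\d)^{\frac k2}\qquad\text{for all }k,l,\c,\d,\label{eq:symb}\\
\int_{\cP(t,x,y)\cap\{\Lambda\leq\rho\}}\o\,d\c&\leq C\rho^C\fm(t,x,y)\qquad\text{for all }\rho\geq1.\label{eq:meas}
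\end{align}
A chain is \emph{turning} if $|\Phi|\leq(1-\d_0)z+C\Lambda^C$ on $\cP$ for some $\d_0>0$.
\end{defn}

We record three simple facts. First, we may cut $C_0$ and $C_m$ into smaller polyhedral cones by adding linear forms. This increases $g$ and changes nothing on the fibres. Second, if $C_j$ lies in a simplicial cone, each coordinate $u_v$ of that cone is a nonnegative combination of the forms in $\cL_j$, so $|du_v|\leq u_v\sqrt{g_0}$. It follows that multiplication by a symbol of size $\fn$ maps $\cK(\fm)$ to $\cK(\fm\fn)$. Third, taking $m=1$ and $L_0\perp L_1$, we see that
\begin{align}\label{eq:trivial}
\Theta_\z\cdot(\text{a symbol of size }\fn)\in\cK(t^{-\frac n2}\fn).
\end{align}
The chains in \eqref{eq:trivial} are turning, because $\Phi=0$.

\begin{prop}\label{prop:nonst}
The integral \eqref{eq:term} converges absolutely, with a bound $C(\Re\z)\,\fm$ which is locally uniform in $\z$. Its value is $O(\fm)$ uniformly in $\z\in Z$.
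\end{prop}

\begin{proof}
We have $dE=\sum_j(\tau_jv_j\cdot dv_j+\frac12|v_j|^2d\tau_j)$, so $\Lambda\leq C(1+E)$. With \eqref{eq:meas}, this gives the first assertion.

Suppose $g_\c(\d)\leq\frac14$ and put $\c'=\c+\d$. Then $\c'\in\cP$, and $\sqrt{\tau_j}\,|v_j'-v_j|\leq1$ by \eqref{eq:Taylor}. Since $\tau_j'\,dv_j'=\tau_j\,dv_j-(v_j'-v_j)\,d\tau_j$, the forms $g_\c$ and $g_{\c'}$ are comparable. Thus $g$ is a slowly varying metric on the fibre. By \cite[Theorem 1.4.10]{H}, there is a partition of unity subordinate to $g$-balls $B$ of a small fixed radius, with bounded overlap and with derivatives bounded with respect to $g$.

On $B$ we use affine coordinates which are orthonormal at the centre. By \eqref{eq:Taylor}, all derivatives of $E$ of order at least two are bounded. So $\Lambda$ is comparable to a constant $\Lambda_B$ on $B$. If $\Lambda_B$ is large, a fixed directional derivative of $E$ is $\gtrsim\Lambda_B$ throughout $B$. We integrate by parts $N$ times in that direction and use $|e^{-\z E}|\leq1$. The contribution of $B$ is then $O(\int_B\o\Lambda^{-N}d\c)$, and this bound is trivial if $\Lambda_B$ is bounded. For large $N$, the sum over $B$ is $O(\fm)$ by \eqref{eq:meas}.
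\end{proof}

\subsection{Operations on the kernels}

We put $\cD=-t\pa_t-\frac n2+\frac{|x|^2+|y|^2}{2t}$. Since $K/\Theta$ depends only on $z,\hat x,\hat y$, we have
\begin{align}\label{eq:D}
|x|\pa_{|x|}K=\cD K-t^{-1}|x|^2K.
\end{align}
Let $k(t,x_1,y_1)=(2\pi t)^{-1/2}e^{-(x_1-y_1)^2/2t}$.

\begin{lem}\label{lem:oper}
$(i)$ If $K\in\cK(t^{-n/2})$, then $\cD K\in\cK(t^{-n/2}(1+z))$.

\noindent$(ii)$ If $F'\in\cK(\fm')$ on $X'$, then $kF'\in\cK(t^{-1/2}\fm')$ on $\re\times X'$. Writing $x=(x_1,x')$, we can choose its chains so that
\begin{align}\label{eq:Phiprod}
|\Phi|\leq\frac{|x_1y_1|+|x'||y'|}{t}+C\Lambda^4.
\end{align}
\end{lem}

\begin{proof}
$(i)$ Substituting $\tau_j\mapsto t\tau_j$ in \eqref{eq:term} and differentiating, we see that $\cD$ replaces $a_\z$ by $(\z\Phi-\cT-m+1-\frac n2)a_\z$. We check the conditions of Definition \ref{def:class} for the weight $\o(1+z+|\Phi|)$. Then the new integral converges absolutely, and Fubini's theorem justifies the differentiation.

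Condition \eqref{eq:meas} follows from \eqref{eq:Phi}. For \eqref{eq:symb}, note that $\cT\Phi=-\Phi$ and
\begin{align*}
\Phi=\frac{x\cdot y}{t}-N,\qquad N=\frac1{2t}\sum_{i<j}\tau_i\tau_j|v_i-v_j|^2.
\end{align*}
The first term is a symbol of size $z$. If $g_\c(\d)\leq1$, then $N(\c+s\d)$ extends holomorphically to $|s|\leq\frac12$. On this disc, $v_j$ changes by at most $\tau_j^{-1/2}$, and $\tau_j$ and $t$ change by bounded factors. As $\tau_i\tau_j/t\leq\min(\tau_i,\tau_j)$, the extension is $O(1+N(\c))$. Cauchy's estimates give \eqref{eq:symb}.

\noindent$(ii)$ Given a term of $F'$, replace each $L_j$ by $\re\times L_j$ and cut the end cones along $x_1=0$ and $y_1=0$. Multiply the amplitude by $\prod_j(\z/2\pi\tau_j)^{1/2}$ and the weight by $\prod_j\tau_j^{-1/2}$. By the semigroup property of $k$, this multiplies the term by $k_\z$. Condition \eqref{eq:symb} is clear.

Write $\c=(\c_1,\c')$ and $\bar v=(x_1-y_1)/t$. Then
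\begin{align*}
E=\tfrac12t\bar v^2+N_1+E',\qquad N_1=\frac12\sum_j\tau_j(v_{j,1}-\bar v)^2.
\end{align*}
Suppose $\Lambda(\c)\leq\rho$. Varying only the first coordinates of the inner points gives $N_1\leq\rho^2/2$. For fixed durations, this confines those coordinates to an ellipsoid of volume $C\rho^{m-1}t^{-1/2}\prod_j\tau_j^{1/2}$.

Next, lift a vector $\d'$ tangent to the fibre of $\c'$ by requiring $d(w_{j,1}-w_{j-1,1})=\bar v\,d\tau_j$. For the lift, $\tau_j\,dv_{j,1}=(\bar v-v_{j,1})d\tau_j$. Hence $g\leq(1+\rho^2)g'(\d')$ and $|dN_1|\leq\rho^2\sqrt{g'(\d')}$, so that $\Lambda'(\c')\leq C\rho^2$. This proves \eqref{eq:meas}. Finally, $\Phi=x_1y_1/t-N_1+\Phi'$, and \eqref{eq:Phiprod} follows from \eqref{eq:Phi} for $\c'$.
\end{proof}

We define the convolution by
\begin{align*}
(F*\cR)_\z(t,x,y)=\z^{-1}\int_0^t\!\!\int_XF_\z(t-s,x,w)\cR_\z(s,w,y)\,dw\,ds.
\end{align*}
We set $\iota=0$ if $n=2$ and $\iota=1$ if $n\geq3$.

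\begin{prop}\label{prop:conv}
Let $n\geq2$ and $\cK_*=\cK(t^{-n/2}(1+z^{-1/2}))$. Suppose that $F\in\cK_*$, and that $\cR\in\cK(t^{-n/2}|x|^{-2}(z+\iota))$ is represented by turning chains. Then $F*\cR\in\cK_*$.
\end{prop}

\begin{proof}
Take one term of $\cR$ and one term of $F$ whose variable $w$ lies in the same cell. Embed the two ambient spaces isometrically in a third one, so that the two copies of $w$ coincide, and concatenate the chains. At the junction we use both sets of linear forms. The amplitudes and the weights are multiplied. The actions add, and the new form $g$ dominates the two old ones. So \eqref{eq:symb} holds. Once \eqref{eq:meas} is proved, Proposition \ref{prop:nonst} and Fubini's theorem identify the new integral with the convolution.

Fix $t,x,y,\rho$. Let $\mathcal{C}$ be the set of junction points and times $(w,s)$ of the paths with $\Lambda\leq\rho$. Both parts of such a path have $\Lambda\leq\rho$ in their own fibres, so we may apply \eqref{eq:meas} to each part. We introduce the variables
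\begin{align*}
\s=\frac{s|x|^2}{t(t-s)},\qquad W=\frac{|x|\,w}{t-s}.
\end{align*}
The values of $z$ for the two parts are $z_1=z|W|/\s$ and $z_2=|W|$. Moreover, $|w|^{-2}ds=|W|^{-2}d\s$ and $(s(t-s))^{-n/2}dw=(t\s)^{-n/2}dW$. Thus it suffices to show
\begin{align}\label{eq:I}
\iint_{\mathcal{C}}\s^{-\frac n2}\big(1+|W|^{-\frac12}\big)\frac{z_1+\iota}{|W|^2}\,dW\,d\s\lesssim\rho^C(1+z^{-\frac12}).
\end{align}

Given $\c$ with $\Lambda(\c)\leq\rho$, let $\c^*$ be as in Lemma \ref{lem:crit} $(iii)$. By Lemma \ref{lem:crit} $(i)$, $|w-\c^*(s)|\lesssim\rho\sqrt{s(t-s)/t}$. In the variable $W$, this distance is $O(\rho\sqrt\s)$. Lemma \ref{lem:finite} and Lemma \ref{lem:crit} $(ii)$ now give two facts.
\begin{itemize}
\item[(a)] For each $\s$, the section of $\mathcal{C}$ has $dW$-measure $O(\rho^n\s^{n/2})$.
\item[(b)] There are boundedly many numbers $\Phi_k\in[-z,z]$ such that, for each $\c$, some $k$ satisfies $|\Phi(\c^*)-\Phi_k|\lesssim\rho^2$.
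\end{itemize}
Put $b_k=(z^2-\Phi_k^2)^{1/2}$ and
\begin{align*}
Q_k(\s)=z^2+\s^2+2\s\Phi_k=(\s+\Phi_k)^2+b_k^2\geq(\s-z)^2.
\end{align*}
By \eqref{eq:radial} for $\c^*$, we have
\begin{align}\label{eq:WQ}
\big||W|-\sqrt{Q_k(\s)}\big|\lesssim\rho\sqrt\s.
\end{align}
We split the integral \eqref{eq:I} using a large constant $A$.

\smallskip
\noindent\emph{The region $|W|\leq A\rho\sqrt\s$.} Here $|\s-z|\lesssim\rho\sqrt\s$ by \eqref{eq:WQ}. The integrand is locally integrable in $W$; for $n=2$ this uses $\iota=0$. Integration in $W$ leaves
\begin{align*}
C\rho^n\int_{|\s-z|\leq C\rho\sqrt\s}\big(1+\s^{-\frac14}\big)\big(z\s^{-\frac32}+\s^{-1}\big)\,d\s.
\end{align*}
If $z\geq1$, then $\s\gtrsim z/\rho^2$ and the range has length $O(\rho^2\sqrt z)$. If $z\leq1$, then $z^2/\rho^2\lesssim\s\lesssim\rho^2$. In both cases we obtain the bound in \eqref{eq:I}.

\smallskip
\noindent\emph{The region $|W|>A\rho\sqrt\s$.} Here $|W|^2\asymp Q_k(\s)$ and $Q_k(\s)\geq\s$ by \eqref{eq:WQ}. We claim that
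\begin{align}\label{eq:z1}
z_1\lesssim b_k+\rho^C.
\end{align}
Let $W^*,\s^*,z_1^*$ refer to the junction of $\c^*$. By adjacency, $|W^*|,\s^*,z_1^*$ are comparable to $|W|,\s,z_1$. So \eqref{eq:radial} gives $Q_k(\s^*)\geq(1-CA^{-2})|W^*|^2$. Multiplying by $(z/\s^*)^2$, we find
\begin{align*}
(1-CA^{-2})(z_1^*)^2\leq\big(z^2/\s^*+\Phi_k\big)^2+b_k^2.
\end{align*}
By \eqref{eq:partial}, $z^2/\s^*+\Phi_k$ differs by $O(\rho^2)$ from the value of $\Phi$ on the first part of $\c^*$. That part is $C\rho^2$-critical and belongs to a turning chain. Hence $|z^2/\s^*+\Phi_k|\leq(1-\d_0)z_1^*+C\rho^C$, and \eqref{eq:z1} follows if $A$ is large.

By (a) and \eqref{eq:z1}, this region contributes at most
\begin{align*}
C\rho^C\sum_k\int_{Q_k\geq\s}\big(1+Q_k^{-\frac14}\big)\frac{b_k+1}{Q_k}\,d\s.
\end{align*}
On the domain of integration, $Q_k\gtrsim\s+(\s-z)^2$. Thus $Q_k\gtrsim z+(\s-z)^2$ if $z\geq1$, and $Q_k\gtrsim z^2+\s+\s^2$ if $z\leq1$. These bounds and $\int_\re b_kQ_k^{-1}d\s\leq\pi$ prove \eqref{eq:I}.
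\end{proof}

\section{The kernel for large $z$}

We prove the following statement by induction on $n$.

\begin{prop}\label{prop:main}
On every polyhedral cone of dimension $n$, we have $K\in\cK(t^{-n/2})$.
\end{prop}

For $n=1$, the kernel is a sum of terms $ct^{-1/2}e^{-(|x|\pm|y|)^2/2t}$, and these are chains with $m=1$. From now on, let $n\geq2$ and assume the proposition in dimension $n-1$.

\subsection{Decomposition of the kernel}

Let $p\in Y$. We subdivide the cells containing $p$ so that $p$ spans an edge (stellar subdivision), and impose continuity across the new interior facets. This does not change $H$. The projections onto $p^\perp$ of the cells containing $p$ form a polyhedral cone $X_p'$ of dimension $n-1$, which inherits the conditions on the facets. On a conic neighbourhood of $p$, the cone $X$ and its form coincide with those of $X_p=\re\times X_p'$. We denote the objects attached to $X_p$ by $P_p$ and $K_p=kK_p'$.

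Let $\a$ be the angle from $p$, so that $x_1=|x|\cos\a$ and $|x'|=|x|\sin\a$. Choose $\d_p<\pi/8$ such that $\{\a\leq3\d_p\}$ lies in the above neighbourhood. Finitely many of the sets $\{\a<\d_p\}$ cover $Y$. Let $(\chi_p)$ be a subordinate partition of unity on $Y$, smooth on each closed cell. Let $\psi_p=\psi_p(\a)$ be smooth and real, equal to $1$ for $\a\leq2\d_p$ and to $0$ for $\a\geq3\d_p$. The field $\pa_\a=x_1\pa_{|x'|}-|x'|\pa_{x_1}$ is tangent to the facets containing $p$. Hence $\psi_p$ maps the domain of $P_p$ into that of $P$, and
\begin{align*}
\tfrac12P\psi_p=\tfrac12\psi_pP_p-B_p,\qquad B_p=\psi_p'\pa_\a+\tfrac12\big(\psi_p''+(n-2)\cot\a\,\psi_p'\big).
\end{align*}
The operator $B_p$ preserves symbols.

Let $\Pi_p$ be the orthogonal projection onto $\ker P_p$. It vanishes if $n\geq3$, and its kernel is constant on each pair of cells if $n=2$. To remove this zero mode, fix a real function $\varphi\in C_c^\infty((\frac\pi2,\pi))$ with $\int\varphi=1$, and put
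\begin{align*}
\mu(\th)=\sum_{j\in\mathbb{Z}}e^{-\th j^2/2}\int\varphi(s)\cos(js)\,ds.
\end{align*}
This is an average of the heat kernel of the circle away from the diagonal. So $\mu,\mu'=O(e^{-c/\th})$ for $\th\leq1$, and $\mu-1,\mu'=O(e^{-\th/2})$ for $\th\geq1$. We define operators on $L^2(Y)$ by
\begin{align*}
G(\th)&=\sum_p\psi_p\big(e^{-\th P_p/2}-\mu(\th)\Pi_p\big)\chi_p,\\
R(\th)&=\sum_pB_p\big(e^{-\th P_p/2}-\mu(\th)\Pi_p\big)\chi_p+\mu'(\th)\sum_p\psi_p\Pi_p\chi_p.
\end{align*}
Then $G(0)=1$ and $(\pa_\th+P/2)G=-R$. The supports of $\psi_p'$ and $\chi_p$ are disjoint. So Lemma \ref{lem:offdiag} shows that, for some $c>0$,
\begin{align}\label{eq:R}
R(\th,\hat x,\hat y)\text{ is a symbol in $x,y$ of size }e^{-c/\th-c\th},\text{ uniformly in $\th$}.
\end{align}

On $Y$, we write $*$ for Duhamel convolution in $\th$ and $\dagger$ for the adjoint. With $U(\th)=e^{-\th P/2}$, Duhamel's formula gives $U=G+U*R=G^\dagger+R^\dagger*U$. Hence, for every $M\geq1$,
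\begin{align}\label{eq:Levi}
U=\sum_{j=0}^{M-1}G*R^{*j}+G^\dagger*R^{*M}+\cE,\qquad \cE=R^\dagger*U*R^{*M}.
\end{align}

We lift this identity to $X$ by means of the Hartman--Watson function $h$ of Appendix \ref{app:HW}. For a kernel $\mathcal{A}(\th,\hat x,\hat y)$, put
\begin{align*}
\cS\mathcal{A}(t,x,y)=\Theta\,z^{-d}\int_0^\infty h(z,\th)\mathcal{A}(\th,\hat x,\hat y)\,d\th.
\end{align*}
By \eqref{eq:Cheeger} and \eqref{eq:HW}, $\cS U=K$, and likewise on $X_p$. The operators $G(\th)$ and $G(\th)^\dagger$ are uniformly bounded on $L^\infty(Y)$. With \eqref{eq:R}, this shows that the convolutions of $|G|$ and $|G^\dagger|$ with powers of $|R|$ are bounded functions. So Lemma \ref{lem:hom} applies. Setting $\cR=|x|^{-2}\cS R$, we obtain
\begin{align}\label{eq:decomp}
K=\sum_{j=0}^{M-1}\cS G*\cR^{*j}+\cS G^\dagger*\cR^{*M}+\cS\cE
\end{align}
for real time.

\subsection{Estimates for the principal terms}

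\begin{lem}\label{lem:principal}
The kernels $\cS G$ and $\cS G^\dagger$ belong to $\cK(t^{-n/2})$. The kernel $\cR$ belongs to $\cK(t^{-n/2}|x|^{-2}(z+\iota))$ and is represented by turning chains.
\end{lem}

\begin{proof}
By the induction hypothesis and Lemma \ref{lem:oper} $(ii)$, $K_p\in\cK(t^{-n/2})$. We restrict the end cones of its chains to cells of $X$. Then $\psi_pK_p\chi_p$ and $\chi_pK_p\psi_p$ belong to $\cK(t^{-n/2})$ on $X$. By \eqref{eq:D} on $X_p'$, with $\cD'$ the operator $\cD$ of that cone,
\begin{align*}
\pa_\a K_p=\frac{x_1}{|x'|}\,k\,\cD'K_p'-\frac{|x'|y_1}{t}K_p.
\end{align*}
On the support of $\psi_p'$, we have $|x'|\asymp x_1\asymp|x|$. So Lemma \ref{lem:oper} gives $B_pK_p\chi_p\in\cK(t^{-n/2}(1+z))$.

Cut the end cones of these chains into cones of small angular diameter, and discard those on which the cut-offs vanish. We may then assume that $\a(x),\a(y)<\pi/2$ and $\a(x)-\a(y)\geq\d_p/2$ on the whole of $\cP$. By \eqref{eq:Phiprod}, $|\Phi|\leq z\cos(\d_p/2)+C\Lambda^4$, so the chains are turning. This completes the proof for $n\geq3$.

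Let $n=2$. By \eqref{eq:HW} and the identity $\sum_jI_{|j|}(z)\cos(js)=e^{z\cos s}$, we have $\cS(\mu\Pi_p)=\Theta f_0(z)\Pi_p$ and $\cS(\mu'\Pi_p)=\Theta f_1(z)\Pi_p$, where
\begin{align*}
f_0(z)=\int e^{z\cos s}\varphi(s)\,ds,\qquad f_1(z)=\frac12\int e^{z\cos s}\varphi''(s)\,ds.
\end{align*}
Integration by parts shows that $f_0(\z z)$ and $f_1(\z z)$ are symbols of size $1$. So these terms are covered by \eqref{eq:trivial}.

It remains to improve the size of $\cR$ from $1+z$ to $z$. For $(1-\eta(z))\cR$ there is nothing to prove. For $\eta(z)\cR$, note that $X_p$ carries a direct sum of Dirichlet and Neumann Laplacians on half-planes, so the numbers $\n_k$ for $P_p$ are integers. Moreover, the entire functions $I_0-f_0$ and $f_1$ vanish at $z=0$. By Proposition \ref{prop:small} on $X_p$ with $\n=1$, the function $\eta(z)(\cS R)_\z/\Theta_\z$ is a symbol of size $z$. We conclude by \eqref{eq:trivial}.
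\end{proof}

\subsection{Estimate for the remainder}

\begin{lem}\label{lem:rem}
If $M$ is large, then $\cS\cE$ extends holomorphically to $\Re t>0$, and $(1-\eta(z))(\cS\cE)_\z\in\cK(t^{-n/2})$.
\end{lem}

\begin{proof}
If $\th_1+\dots+\th_M\leq\th$, then $\sum_j\th_j^{-1}\geq M^2/\th$. Also, $U(\th)$ is a contraction on $L^\infty(Y)$. So \eqref{eq:R} shows that $\cE(\th)$ is a symbol in $x,y$ of size $e^{-cM^2/\th}$, uniformly in $\th$. We choose $M$ with $cM^2\geq6$. By \eqref{eq:Yor} and \eqref{eq:Yorbound},
\begin{align*}
\cS\cE=\Theta\,z^{-d}\int_\re e^{-z\cosh\xi}\,\Psi(\xi,\hat x,\hat y)\,d\xi,\qquad \Psi=\frac12\int_0^\infty\pa_\xi q(\xi,\th)\,\cE(\th)\,d\th,
\end{align*}
and each $\pa_\xi^l\Psi$ is a symbol of size $1$, uniformly in $\xi$. This formula gives the holomorphic extension.

Consider the chain with $m=2$ and $L_1=\{0\}$, whose paths pass through the vertex. Put $e^\xi=|x|\tau_1/(|y|\tau_2)$. Then $\Phi=-z\cosh\xi$, and $d\xi=t\,d\tau_1/(\tau_1\tau_2)$ on each fibre. Therefore $(1-\eta(z))(\cS\cE)_\z$ is a finite sum of terms \eqref{eq:term} with amplitude
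\begin{align*}
\z\,t^{-\frac n2}z^{-d}(1-\eta(z))\,\frac{t}{\tau_1\tau_2}\,\Psi(\xi,\hat x,\hat y).
\end{align*}
It satisfies \eqref{eq:symb} with $\o=t^{-n/2}1_{\{z\geq1\}}\,t/(\tau_1\tau_2)$, even with $g_0$ in place of $g$. If $z\geq1$ and $\Lambda\leq\rho$, then \eqref{eq:Phi} gives $\cosh\xi\leq1+C\rho^2$. This proves \eqref{eq:meas}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:principal} and repeated use of Proposition \ref{prop:conv}, each convolution in \eqref{eq:decomp} belongs to $\cK(t^{-n/2}(1+z^{-1/2}))$. These convolutions converge absolutely, with bounds locally uniform in $\z$, by Proposition \ref{prop:nonst}. Their factors are holomorphic in $\z$, so the convolutions are holomorphic as well, with values in $L^1_{\mathrm{loc}}$. Hence \eqref{eq:decomp} extends from real $\z$ to all $\z\in Z$. Together with Lemma \ref{lem:rem}, this gives $(1-\eta(z))K_\z\in\cK(t^{-n/2})$. Finally, $\eta(z)K_\z\in\cK(t^{-n/2})$ by Proposition \ref{prop:small} and \eqref{eq:trivial}.
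\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:main} and \ref{prop:nonst} give $|K_\z|\leq Ct^{-n/2}$ for $\z\in Z$ and almost all $(t,x,y)$. The bound holds for every $t>0$ because the semigroup is strongly continuous. Estimate \eqref{eq:disp} follows since $e^{-(\varepsilon-it)H}\to e^{itH}$ strongly as $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
$(i)$ By scaling, we may take $\l=1$. Write
\begin{align*}
\beta(\sqrt r)e^{it\sqrt r}=\int_\re k_t(s)e^{-(1-is)r}\,ds\qquad(r\geq0).
\end{align*}
Plancherel's theorem gives $\|k_t\|_{L^2}\leq C$. Integration by parts gives $|k_t(s)|\leq C_N(1+|t|+|s|)^{-N}$ unless $|s|\asymp|t|$. By Theorem \ref{thm:main}, the norm in \eqref{eq:wave} is at most $C\int|k_t(s)|(1+|s|)^{-n/2}ds\lesssim(1+|t|)^{-(n-1)/2}$. The same formula with $k_0$ shows that $\|\beta(\sqrt H/\l)e^{itH}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}$ on cones.

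\noindent$(ii)$ Triangulate $\overline\Omega$. The open star of each vertex is isometric to an open subset of a polyhedral cone, with the same conditions on the facets. Partition $\Omega$ into finitely many sets, each lying in such a star at distance more than $\d>0$ from its complement. Let $F(r)$ be the even extension of $\beta(r/\l)e^{itr}$ or of $\beta(r/\l)e^{itr^2}$. Write $F=F_1+F_2$, where $\hat F_1$ is the product of $\hat F$ and a smooth even cut-off which is supported in $[-\d,\d]$ and equals $1$ on $[-\d/2,\d/2]$.

If $t_0$ is small, integration by parts gives $|F_2(r)|\leq C_N(1+|r|)^{-N}$ in the stated ranges of $t$ and $\l$. So $F_2(\sqrt H)$ is uniformly bounded from $L^1$ to $L^\infty$, both on $\Omega$ and on the cones. By finite propagation speed, $F_1(\sqrt H)$ acts on functions supported in one set of the partition exactly as it does on the corresponding cone. The claim now follows from $(i)$, since both asserted bounds are $\gtrsim1$.

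\noindent$(iii)$ Decompose $\re^{2N}$ into simplicial cones so that the diagonals are unions of faces of codimension at least two. Away from the diagonals, the vector potential is the closed form $a\sum_{j<k}d\arg(x_j-x_k)$. It has a primitive in each open cell, and the primitives in neighbouring cells differ by a constant on their common facet. The corresponding gauge transformation preserves all $L^p$ norms, and turns the magnetic form into the form of a polyhedral cone with conditions (K). The form domains agree because faces of codimension two have zero capacity. So Theorem \ref{thm:main} applies with $n=2N$.
\end{proof}

\appendix

\section{Miscellaneous}

\subsection{Eigenfunctions on the cross section}

The form domains on $X$, $Y$ and $\Omega$ are stable under multiplication by bounded Lipschitz functions, and the forms decrease under $f\mapsto\min(1,|f|)f/|f|$. The Sobolev and Nash inequalities hold cell by cell. We use the following standard consequences \cite{O,CS}. The heat semigroups are contractions on $L^1$ and $L^\infty$, and $(1+H)^{-n}$ maps $L^2$ to $L^\infty$. The cosine propagators have propagation speed at most one for the path metric. By Caccioppoli's inequality and Moser's iteration, a function $f$ which is harmonic for the form on a ball $B(x,2\d)\subset X$ satisfies
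\begin{align}\label{eq:Moser}
\d^{\frac n2}\sup_{B(x,\d)}|f|+\d\,\|\nabla f\|_{L^2(B(x,\d))}\lesssim\|f\|_{L^2(B(x,2\d))}.
\end{align}
Balls of radius $\d$ in $X$ have volume $O(\d^n)$.

\begin{lem}\label{lem:eigen}
We have $\#\{k\mid\n_k\leq\l\}\lesssim(1+\l)^{n-1}$. On each cell,
\begin{align*}
|(u\pa_u)^\kappa\phi_k(\hat x)|\leq C_\kappa(1+\n_k)^{|\kappa|+\frac n2}\qquad(\kappa\in\mathbb{N}^n).
\end{align*}
\end{lem}

\begin{proof}
The first bound follows by Neumann bracketing. For the second, note that $f=|x|^{\n_k-d}\phi_k(\hat x)$ is harmonic away from the vertex. Fix $x$ in an open cell with $|x|=1$, and order its coordinates so that $u_1\geq\dots\geq u_n>0$. Let $B_i$ be the ball with centre $x$ and radius $\d_i=c\,4^{-i}u_i/(1+\n_k)$, where $c$ is small, and put $B_{n+1}=\{x\}$. By \eqref{eq:Moser}, $\sup_{B_1}|f|\lesssim(1+\n_k)^{n/2}$.

The ball $B_i$ lies in $\{u_i>0\}$. There, small translations in $u_i$ are isometries which preserve the facets and their conditions. Taking difference quotients, we see that $\pa_{u_i}$ preserves harmonic functions on $B_i$. So \eqref{eq:Moser} gives $\sup_{B_{i+1}}|\pa_{u_i}^l\tilde f|\lesssim\d_i^{-l}\sup_{B_i}|\tilde f|$ for every harmonic $\tilde f$ on $B_i$. We apply this for $i=1,\dots,n$ in turn, and then multiply by $|x|^{d-\n_k}$.
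\end{proof}

\begin{lem}\label{lem:offdiag}
Let $\Pi$ be the projection onto $\ker P$, and let $\d>0$. There is $c>0$ with the following property. On the set where $\hat x$ and $\hat y$ are at distance more than $\d$, the kernel of $e^{-\th P/2}$ is a symbol of size $e^{-c/\th}$ for $\th\leq1$. The kernel of $e^{-\th P/2}-\Pi$ is a symbol of size $e^{-c\th}$ for $\th\geq1$.
\end{lem}

\begin{proof}
The second claim follows from Lemma \ref{lem:eigen}. For the first, we write
\begin{align*}
e^{-\th P/2}=(2\pi\th)^{-\frac12}\int_\re e^{-s^2/2\th}\cos(s\sqrt P)\,ds.
\end{align*}
By finite propagation speed, inserting the factor $1-\eta(2|s|/\d)$ does not change the kernel on the set in question. The resulting operator is $F_\th(\sqrt P)$ with $|F_\th(\n)|\leq C_Ne^{-c/\th}(1+\n)^{-N}$ for all $N$. Lemma \ref{lem:eigen} applies again.
\end{proof}

\subsection{Stability of broken paths}

\begin{lem}\label{lem:stab}
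Let $\c,\c'$ be Lipschitz paths on $[0,t]$ with $\c(0)=\c'(0)$. Let $0=t_0<\dots<t_m=t$ and $0=t_0'<\dots<t_m'=t$ be partitions whose steps satisfy $\tau_j'/\tau_j\in[\frac12,2]$. Put $\d_j=\c'(t_j')-\c(t_j)$. Suppose that vectors $\xi_1,\dots,\xi_m$, with $\kappa_j=\xi_{j+1}-\xi_j$, satisfy
\begin{gather*}
\int_{t_{j-1}}^{t_j}|\dot\c-\xi_j|^2ds+\int_{t_{j-1}'}^{t_j'}|\dot\c'-\xi_j|^2ds\leq\rho,\\
\big||\xi_i|^2-|\xi_j|^2\big|\min(\tau_i,\tau_j)\leq\rho,\qquad |\kappa_j\cdot\d_j|\leq\rho.
\end{gather*}
Then $|\c(s)-\c'(s)|^2\leq C_m\rho s$ for $0\leq s\leq t$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=1$ being clear. The first hypothesis gives
\begin{align}\label{eq:incr}
\d_j-\d_{j-1}=(\tau_j'-\tau_j)\xi_j+O(\sqrt{\rho\tau_j}).
\end{align}

Suppose first that $|\kappa_j|^2\min(\tau_j,\tau_{j+1})\leq2\rho$ for some $j$. Let $i\in\{j,j+1\}$ be the index of the shorter step. Delete $t_j$ and $t_j'$, and discard $\xi_i$. The first two hypotheses persist with $C\rho$ in place of $\rho$. For the third, it is enough that $\kappa_j\cdot(\d_i-\d_{i-1})=O(\rho)$. This follows from \eqref{eq:incr} and
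\begin{align*}
2|\kappa_j\cdot\xi_i|\leq|\kappa_j|^2+\big||\xi_{j+1}|^2-|\xi_j|^2\big|\leq3\rho/\tau_i.
\end{align*}
So the induction hypothesis applies.

Otherwise, for all $j$ we have $|\kappa_j|^2\min(\tau_j,\tau_{j+1})>2\rho$, and hence
\begin{align*}
-2\kappa_j\cdot\xi_j=|\kappa_j|^2-\big(|\xi_{j+1}|^2-|\xi_j|^2\big)\geq\tfrac12|\kappa_j|^2.
\end{align*}
Put $s_j=t_j'-t_j$ and $\varepsilon_j=\d_j-s_j\xi_j$. The third hypothesis and \eqref{eq:incr} give
\begin{align*}
|s_j\kappa_j|\leq4|\varepsilon_j|+C\sqrt{\rho\tau_j},\qquad \varepsilon_{j+1}=\varepsilon_j-s_j\kappa_j+O(\sqrt{\rho\tau_{j+1}}).
\end{align*}
Since $\varepsilon_1=O(\sqrt{\rho\tau_1})$, we obtain $|s_j\kappa_j|\lesssim\sqrt{\rho t_j}$ for all $j$. Finally,
\begin{align*}
\c(s)=\c(0)+s\xi_1+\sum_j(s-t_j)_+\kappa_j+O(\sqrt{\rho s}),
\end{align*}
and similarly for $\c'$. The $j$th terms of the two sums differ by at most $|s_j\kappa_j|$, and both vanish if $s\leq t_j/2$.
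\end{proof}

\subsection{The Hartman--Watson function}\label{app:HW}

There is a function $h(z,\th)\geq0$ on $(0,\infty)^2$ such that
\begin{align}\label{eq:HW}
I_\n(z)=\int_0^\infty e^{-\th\n^2/2}h(z,\th)\,d\th\qquad(\n\geq0).
\end{align}
Yor's formula (\cite{Y}, see also \cite[\S2]{MY}) states that $h=z\int_0^\infty e^{-z\cosh\xi}q(\xi,\th)\sinh\xi\,d\xi$, where
\begin{align*}
q(\xi,\th)=(2\pi^3\th)^{-\frac12}e^{(\pi^2-\xi^2)/2\th}\sin(\pi\xi/\th).
\end{align*}
Since $q$ is odd in $\xi$, integration by parts gives
\begin{align}\label{eq:Yor}
h(z,\th)=\frac12\int_\re e^{-z\cosh\xi}\,\pa_\xi q(\xi,\th)\,d\xi.
\end{align}
We also have
\begin{align}\label{eq:Yorbound}
|\pa_\xi^lq(\xi,\th)|\leq C_l\,\th^{-\frac32}e^{5/\th}\qquad(l\geq1).
\end{align}
For $\th\leq1$, this follows from $\pi^2/2<5$. For $\th\geq1$, we write $q=(2\pi^3\th)^{-1/2}\operatorname{Im}e^{-(\xi-i\pi)^2/2\th}$ and apply the mean value theorem in the imaginary direction.

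\begin{lem}\label{lem:hom}
If $|\mathcal{A}_1|*|\mathcal{A}_2|$ is bounded, then $\cS(\mathcal{A}_1*\mathcal{A}_2)=\cS\mathcal{A}_1*(|x|^{-2}\cS\mathcal{A}_2)$.
\end{lem}

\begin{proof}
Consider the radial kernels $h_\th=\Theta z^{-d}h(z,\th)$. By Fubini's theorem, it suffices to show that
\begin{align*}
h_{\th_1}*(|x|^{-2}h_{\th_2})=h_{\th_1+\th_2}
\end{align*}
for almost all $\th_1,\th_2$, where the convolution is in time and in the radial variable. Both sides are nonnegative. We compare their Laplace transforms at $(\n^2/2,\n'^2/2)$, with $\n,\n'>0$ and $\n\neq\n'$. By \eqref{eq:HW}, these are
\begin{align*}
K^\n*(|x|^{-2}K^{\n'})\qquad\text{and}\qquad\frac{2(K^\n-K^{\n'})}{\n'^2-\n^2},
\end{align*}
where $K^\n=\Theta z^{-d}I_\n(z)$ is the heat kernel of $\frac12(-\pa_r^2-\frac{n-1}{r}\pa_r+\frac{\n^2-d^2}{r^2})$. They are equal by Duhamel's formula, and the Laplace transform is injective.
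\end{proof}

\end{document}
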